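# Three-dimensional solitary water waves are subcritical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a fully localised three-dimensional solitary water wave with surface tension, on water of finite depth $h$, has speed $c<\sqrt{gh}$. In particular, there are no three-dimensional pure capillary solitary waves in finite depth. The wave is assumed to have finite energy. It may be large and may overhang, and no symmetry or rate of decay is assumed. We also show that the elevation of every nontrivial wave changes sign and cannot be $o(|x|^{-2})$. In infinite depth we exclude pure capillary waves with slopes up to $40.2^\circ$. The proofs rest on Rellich's identity.

## 1. Introduction

### 1.1. The problem

Write points of $\mathbb R^3$ as $(x,z)$ with $x=(x_1,x_2)$. Fix the surface tension $\sigma>0$, gravity $g\ge0$, depth $0<h<\infty$ and speed $c>0$. A *solitary wave* is a pair $(\Omega,\phi)$ with the following properties.

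**(A1) Geometry.** The set $\Omega$ is open and connected, has $C^2$ boundary, and satisfies
$$\mathbb R^2\times(-h,-h+\delta)\subset\Omega\subset\mathbb R^2\times(-h,Z)$$
for some $\delta,Z>0$. Over $\{|x|>R_0\}$, for some $R_0$, it is the region $-h<z<\eta(x)$, where $\nabla\eta$ is bounded and $\eta\to0$ at infinity.

The free surface is $\Sigma=\partial\Omega\setminus\{z=-h\}$. It need not be a graph over $\{|x|\le R_0\}$. Its outer normal is $n=(n',n_3)$, with $n'=(n_1,n_2)$, and $\kappa=\operatorname{div}_\Sigma n$. We define $\eta$ on all of $\mathbb R^2$ by
$$\eta(x)=|\Omega_x|-h,\qquad \Omega_x=\{z:(x,z)\in\Omega\}.$$

**(A2) Equations.** The potential $\phi\in C^1(\overline\Omega)$ is harmonic, $\phi_z=0$ on $z=-h$, and
$$\partial_n\phi=cn_1,\qquad \tfrac12|\nabla\phi|^2-c\,\partial_1\phi+gz+\sigma\kappa=0\qquad\text{on }\Sigma.\tag{1.1}$$

**(A3) Finite energy.** We have $\nabla\phi\in L^2(\Omega)$, $\nabla\eta\in L^2(|x|>R_0)$ and $g\eta\in L^2(\mathbb R^2)$.

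When $g=0$, we do not assume $\eta\in L^2$. The wave is *trivial* if $\Sigma=\{z=0\}$ and $\phi$ is constant.

### 1.2. Previous results

In two dimensions, existence of solitary waves has been decided for every combination of gravity, surface tension and finite or infinite depth. Ifrim and Tataru [13] excluded pure gravity and pure capillary waves in deep water. Ifrim, Pineau, Tataru and Taylor [12] settled the last case by excluding pure capillary waves in finite depth.

In three dimensions the situation was as follows.

* **Gravity and surface tension.** Small solitary waves exist in finite depth, for strong surface tension (Groves–Sun [10]) and for weak surface tension (Buffoni–Groves–Wahlén [3]). They also exist in infinite depth [4]. Along the family in [10], $c^2/gh\uparrow1$.
* **Pure gravity.** Craig [6] excluded waves of elevation by a maximum principle. Lokharu and Nilsson [14] recently excluded all sufficiently regular waves with $\eta\in H^1\cap W^{1,\infty}$, in finite and infinite depth.
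* **Pure capillarity.** Waves that are small in weighted Sobolev norms are excluded by the scattering theorems of Germain–Masmoudi–Shatah [8] in infinite depth and Wang [16] in finite depth.

To my knowledge, pure capillary waves had not been excluded beyond that regime, and no speed restriction was known for large gravity–capillary waves in finite depth.

### 1.3. New results

**Theorem 1.** *If $c^2\ge gh$, every solitary wave is trivial. In particular, there are no nontrivial pure capillary solitary waves ($g=0$) in finite depth.*

By [10], the constant $1$ in the resulting bound $c^2/gh<1$ is optimal. The case $g=0$ is the three-dimensional counterpart of [12], and it settles the last of the three finite-depth cases above.

Let $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, and write $\xi=k\omega$ with $k=|\xi|$. Put
$$K=\tfrac12\int_\Omega|\nabla\phi|^2,\qquad Q=\tfrac12\int_{\mathbb R^2}|\nabla\phi(x,-h)|^2\,dx.$$

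**Theorem 2.** *For every nontrivial solitary wave there is $P\in\mathbb R^2$ with $cP_1=2K$ such that, outside a null set and uniformly in $\omega$,*
$$\hat\eta(k\omega)=-\frac{hQ+c\,\omega_1(\omega\cdot P)}{gh-c^2\omega_1^2}+o(1)\qquad(k\to0).\tag{1.2}$$
*Moreover $\int\eta_+=\int\eta_-=\infty$, and $\limsup_{|x|\to\infty}|x|^2|\eta(x)|>0$.*

This extends Craig's theorem to arbitrary surface tension in finite depth. For related deep-water results under decay assumptions, see Wheeler [17].

**Theorem 3.** *Let $g=0$ and $\Omega=\{z<\eta(x)\}$, where $\eta\in C^2\cap H^1(\mathbb R^2)$ and*
$$\|\nabla\eta\|_\infty\le 2-2/\sqrt3=0.845\ldots$$
*If $\phi\in C^1(\overline\Omega)$ is harmonic, $\nabla\phi\in L^2(\Omega)$ and (1.1) holds, then $\eta=0$ and $\phi$ is constant.*

Theorem 3 is a partial result: steeper pure capillary waves in infinite depth are not excluded here.

### 1.4. Method and credit

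Carro, Naibo and Soria-Carro [5] apply Rellich's identity, with a constant vector, to the solution of a Neumann problem. They then transplant it to a flat boundary, where it becomes an exact quadratic identity. We do the same for the Neumann problem $\partial_n\phi=cn_1$, with vertical projection in place of their conformal map.

The result is that the whole nonlinearity in Bernoulli's law equals a nonnegative function of integral $Q$, plus the divergence of a finite measure. Related balance laws go back to Benjamin and Olver [2]. We cannot simply integrate this identity, because its linear terms need not be integrable. Instead we take its Fourier transform and approach $\xi=0$ along the linear dispersion relation.

That last device is due to Gravejat [9], who used it for the Gross–Pitaevskii equation. Deducing slow decay from a discontinuity at $\xi=0$ is familiar from the KP equation [7]. The harmonic test functions in Lemma 6 are those of Ablowitz, Fokas and Musslimani [1]. When $g=0$, the energy does not control all the nonlinear terms, and we close the argument with the Stein–Tomas restriction theorem.

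## 2. Two exact identities

In Sections 2–4, $(\Omega,\phi)$ satisfies (A1)–(A3). Constants $C$ may depend on the wave, and $\nabla'$ denotes the horizontal gradient. Define
$$b(x)=\phi(x,-h),\qquad v=\phi-b,\qquad \psi=b+\int_{\Omega_x}\phi_z\,dz,\qquad m=\int_{\Omega_x}\nabla'\phi\,dz.$$
Where $\Sigma$ is a graph, $\psi$ is the trace of $\phi$.

For $\theta\in C_c^\infty(\mathbb R^2)$, regarded as independent of $z$, the divergence theorem gives
$$\int_\Sigma\theta n'\,dS=\int\eta\nabla\theta\,dx,\qquad \int_\Sigma\theta zn_3\,dS=\int\eta\theta\,dx,\qquad \int_\Sigma\theta vn_3\,dS=\int(\psi-b)\theta\,dx.\tag{2.1}$$
Green's formula gives $\int_\Omega\nabla\phi\cdot\nabla\theta=c\int_\Sigma\theta n_1\,dS$. Hence
$$\operatorname{div}m=c\,\partial_1\eta.\tag{2.2}$$

**Lemma 4.** *We have*
$$\nabla b,\ m,\ \psi-b\in L^2(\mathbb R^2),\qquad v\in H^1(\Omega),\qquad v,\ n'\in L^2(\Sigma),\qquad 1-n_3\in L^1(\Sigma).$$
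*The distributions $\eta$ and $\psi$ are tempered. On $\mathbb R^2\setminus\{0\}$ their Fourier transforms are functions, and*
$$\min(k,1)\,\hat\eta,\quad \min(k,1)\,\hat\psi\ \in L^2.\tag{2.3}$$

*Proof.* Reflect $\phi$ evenly across the bed. The mean value inequality bounds $|\nabla b(x)|^2$ by $C\int|\nabla\phi|^2$, where the integral is over the half-ball of radius $\delta$ centred at $(x,-h)$. Thus $\nabla b\in L^2\cap L^\infty$. Since $\Omega$ has bounded thickness, $m$, $\psi-b$ and $\nabla v$ are square integrable.

For $|x|>R_0$ we have $|v(x,z)|^2\le C\int_{\Omega_x}\phi_z^2\,dz$. There we also have $dS\le C\,dx$ and $|n'|^2+(1-n_3)\le C|\nabla\eta|^2$. The part of $\overline\Omega$ over $|x|\le R_0$ is compact. This proves the integrability statements.

Finally, each of $\eta$ and $\psi$ is the sum of an $L^2$ function and a Lipschitz function with gradient in $L^2$. This gives (2.3). ∎

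From now on, $\hat\eta$ and $\hat\psi$ denote these functions on $\mathbb R^2\setminus\{0\}$.

**Lemma 5 (projected Rellich identity).** *There is a finite vector measure $J$ on $\mathbb R^2$ such that*
$$(g-\sigma\Delta)\eta-c\,\partial_1\psi=-\tfrac12|\nabla b|^2-\operatorname{div}J.\tag{2.4}$$
*Consequently there is a continuous function $F$ with $F(0)=Q$ and*
$$(g+\sigma k^2)\hat\eta-ic\xi_1\hat\psi=-F\quad\text{a.e.}\tag{2.5}$$

*Proof.* The vector fields
$$\mathcal R=\tfrac12|\nabla\phi|^2e_3-\phi_z\nabla\phi,\qquad \mathcal L=(\partial_1\phi)e_3-\phi_ze_1$$
are divergence free. For $\mathcal R$, this is Rellich's identity with the vector $e_3$. The divergence theorem applied to $\theta\mathcal R$ and $\theta\mathcal L$ gives
$$\int_\Sigma\theta\,\mathcal R\cdot n\,dS=\tfrac12\int\theta|\nabla b|^2dx-\int_\Omega\phi_z\nabla'\phi\cdot\nabla\theta,$$
$$\int_\Sigma\theta\,\mathcal L\cdot n\,dS=-\int\psi\,\partial_1\theta\,dx.$$
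By (1.1), on $\Sigma$ we have
$$\mathcal R\cdot n=c\,\mathcal L\cdot n-(gz+\sigma\kappa)n_3.$$
The gravity term is evaluated by (2.1). For the curvature term, the first variation of area and (2.1) give
$$\begin{aligned}\int_\Sigma\theta\kappa n_3\,dS&=\int_\Sigma\operatorname{div}_\Sigma(\theta e_3)\,dS=-\int_\Sigma n_3\,n'\cdot\nabla\theta\,dS\\&=-\int\eta\,\Delta\theta\,dx+\int_\Sigma(1-n_3)\,n'\cdot\nabla\theta\,dS.\end{aligned}$$
Together these prove (2.4), with
$$\langle J,\theta\rangle=\int_\Omega\theta\,\phi_z\nabla'\phi-\sigma\int_\Sigma\theta(1-n_3)n'\,dS.$$
This measure is finite by Lemma 4. Take $F=\frac12\widehat{|\nabla b|^2}+i\xi\cdot\hat J$. ∎

We next treat the kinematic condition. Put $\chi=1_\Omega-1_{\{-h<z<0\}}$, so that $\int\chi\,dz=\eta$. Define locally finite measures on $\mathbb R^2$ by
$$\langle\mu_j,\theta\rangle=\int_\Sigma\theta z^jv\,n'\,dS+\int_{\mathbb R^3}\theta z^j\chi\,\nabla b\qquad(j\ge0),$$
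$$\langle\nu_j,\theta\rangle=\int_\Sigma\theta z^jv\,n_3\,dS,\qquad \langle\tau_j,\theta\rangle=\int_\Sigma\theta z^jn_1\,dS\qquad(j\ge1).$$
On $|x|>R_0$ their densities are, respectively,
$$-\eta^j(\psi-b)\nabla\eta+\frac{\eta^{j+1}}{j+1}\nabla b,\qquad \eta^j(\psi-b),\qquad -\eta^j\partial_1\eta.$$
By Lemma 4, each component of $\mu_j$, $\nu_j$ or $\tau_j$ therefore has the form
$$M+\eta f,\qquad \|M\|_{\mathrm{TV}}+\|f\|_{L^2}\le C^{j+1},\tag{2.6}$$
where $M$ is a finite measure. In particular, its Fourier transform lies in $L^\infty+L^2$.

**Lemma 6.** *Let $\lambda(k)=k\tanh(kh)$. Almost everywhere on $0<k<1$,*
$$\lambda\hat\psi+ic\xi_1\hat\eta=G,\tag{2.7}$$
*where*
$$|G-i\xi\cdot\hat\mu_0|\le Ck^2\sum_{j\ge1}\frac{|\hat\mu_j|+|\hat\nu_j|+|\hat\tau_j|}{j!}.\tag{2.8}$$

*Proof.* For $a\in C_c^\infty(\{0<k<1\})$, set
$$H(x,z)=\int a(\xi)e^{-ix\cdot\xi}\,\frac{\cosh k(z+h)}{\cosh kh}\,d\xi.$$
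This function is harmonic, and $H_z=0$ on the bed. It is Schwartz in $x$, uniformly for bounded $z$. Together with Lemma 4, this justifies the integrations by parts below. A superscript $0$ denotes evaluation at $(x,0)$.

Green's formula and $\phi=v+b$ give
$$c\int_\Sigma n_1H\,dS=\int_\Omega\nabla\phi\cdot\nabla H=\int_\Sigma v\,\partial_nH\,dS+\int_\Omega\nabla b\cdot\nabla'H.$$
Integrating by parts in the flat layer $-h<z<0$, we find that the last integral equals
$$\int bH_z^0\,dx+\int_{\mathbb R^3}\chi\,\nabla b\cdot\nabla'H.$$
By (2.1),
$$\int_\Sigma vn_3H_z^0\,dS=\int(\psi-b)H_z^0\,dx,\qquad \int_\Sigma n_1H^0\,dS=\int\eta\,\partial_1H^0\,dx.$$
Therefore
$$\begin{aligned}\int(\psi H_z^0-c\eta\,\partial_1H^0)\,dx={}&-\int_\Sigma v\,n'\cdot\nabla'H\,dS-\int_{\mathbb R^3}\chi\,\nabla b\cdot\nabla'H\\&-\int_\Sigma vn_3(H_z-H_z^0)\,dS+c\int_\Sigma n_1(H-H^0)\,dS.\end{aligned}$$
The left side is $\int a\,(\lambda\hat\psi+ic\xi_1\hat\eta)\,d\xi$.

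On the right side, expand
$$\frac{\cosh k(z+h)}{\cosh kh}=\sum_{j\ge0}d_j(k)\frac{z^j}{j!},$$
where $d_j=k^j$ for even $j$ and $d_j=k^j\tanh(kh)$ for odd $j$. The resulting series for $H$ and $H_z$ converge in the Schwartz topology in $x$, uniformly for bounded $z$. So the right side is $\int aG\,d\xi$, with
$$G=i\xi\cdot\hat\mu_0+\sum_{j\ge1}\frac1{j!}\Big(id_j\,\xi\cdot\hat\mu_j-d_{j+1}\hat\nu_j+c\,d_j\hat\tau_j\Big).$$
This series converges in $L^2(k<1)$ by (2.6). Finally, $0\le d_j\le\max(1,h)k^2$ for $j\ge1$ and $k<1$, which gives (2.8). ∎

**Lemma 7.** *If $Q=0$, the wave is trivial.*

*Proof.* If $Q=0$, then $b$ is constant, and $\phi-b$ has zero Cauchy data on the bed. By reflection and analyticity, $\phi$ is constant in the connected set $\Omega$. Then (1.1) gives $n_1=0$, so $e_1$ is everywhere tangent to $\Sigma$. Since $\Sigma$ is a closed subset of $\mathbb R^3$, it is a union of lines parallel to $e_1$. Because $\eta\to0$, all these lines lie in $\{z=0\}$. ∎

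## 3. The case $g>0$

Here $\eta\in L^2$. By (2.6), the measures $\mu_j,\nu_j,\tau_j$ are finite, with total variation at most $C^{j+1}$. Thus (2.8) gives
$$G=i\xi\cdot P+o(k),\qquad P:=\hat\mu_0(0)=\int_\Sigma v\,n'\,dS+\int\eta\nabla b\,dx.\tag{3.1}$$

We claim that
$$cP_1=2K.\tag{3.2}$$
First apply Green's formula to $\phi$ and $\theta(x/R)v$, where $\theta\in C_c^\infty$ equals $1$ near $0$. Letting $R\to\infty$ and using Lemma 4, we obtain
$$\int_\Omega\nabla\phi\cdot\nabla v=c\int_\Sigma vn_1\,dS.$$
Next, $m-c\eta e_1\in L^2$ is divergence free by (2.2). By Plancherel's theorem it is orthogonal to the curl-free field $\nabla b\in L^2$. Hence
$$\int_\Omega\nabla'\phi\cdot\nabla b=\int m\cdot\nabla b\,dx=c\int\eta\,\partial_1b\,dx.$$
Adding the two identities proves (3.2).

Multiply (2.5) by $\lambda$ and (2.7) by $ic\xi_1$, and add:
$$\big[(g+\sigma k^2)\lambda-c^2\xi_1^2\big]\hat\eta=-\lambda F+ic\xi_1G.$$
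Divide by $k^2$ and use (3.1). Almost everywhere, and uniformly in $\omega$ as $k\to0$,
$$\big[gh-c^2\omega_1^2+O(k^2)\big]\hat\eta(k\omega)=-\big[hQ+c\,\omega_1(\omega\cdot P)\big]+o(1).\tag{3.3}$$

**Proof of Theorem 1 for $g>0$.** Suppose that $c^2\ge gh$ and the wave is nontrivial. Then $Q>0$ by Lemma 7. Choose a unit vector $\omega^*$ with
$$\omega_1^*=\sqrt{gh}/c,\qquad \omega_2^*P_2\ge0.$$
By (3.2),
$$hQ+c\,\omega_1^*(\omega^*\cdot P)\ge hQ+2K(\omega_1^*)^2>0.$$

Consider the region $0<k<k_0$, $|\omega-\omega^*|\le k^2$, with $k_0$ small. There the bracket on the left of (3.3) is $O(k^2)$, while the right side is bounded away from zero. So $|\hat\eta|\ge C^{-1}k^{-2}$ almost everywhere in this region, and
$$\int|\hat\eta|^2d\xi\ge C^{-1}\int_0^{k_0}k^{-4}\,k^2\,k\,dk=\infty.$$
This contradicts $\eta\in L^2$. ∎

**Proof of Theorem 2.** By Theorem 1, whose proof is completed independently in Section 4, we have $c^2<gh$. In particular $g>0$, and (3.3) gives (1.2).

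Call the leading term in (1.2) $A(\omega)$. It is continuous, and it is not constant, because
$$A(e_1)=-\frac{hQ+2K}{gh-c^2}<-\frac Qg=A(e_2).$$
So $\hat\eta$ has no continuous representative, and $\eta\notin L^1$.

Choose a Schwartz function $\theta\ge0$ with $\theta(0)=1$ and $\hat\theta$ compactly supported. Since $\hat\eta$ is bounded near $0$, the integrals $\int\eta(x)\theta(x/R)\,dx$ stay bounded as $R\to\infty$. If one of $\eta_\pm$ were integrable, Fatou's lemma would make the other integrable too. Hence neither is integrable.

Finally, choose $a\in C_c^\infty(\mathbb R^2\setminus\{0\})$ with $\int a=0$ and $\int a(\xi)A(\xi/|\xi|)\,d\xi\ne0$. Then
$$\int R^2\eta(Ry)\,\hat a(y)\,dy=\int\hat\eta(\xi/R)\,a(\xi)\,d\xi$$
has a nonzero limit as $R\to\infty$. Since $\hat a(0)=0$, we have $|y|^{-2}\hat a\in L^1$. If $\eta=o(|x|^{-2})$, dominated convergence would make the limit zero, a contradiction. ∎

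## 4. The case $g=0$

By Lemma 7, it suffices to prove that $F(0)=0$.

### 4.1. A scalar equation

The function $q(\xi)=(\tanh(kh)/k)^{1/2}$ is smooth, even and positive, and $q(0)=\sqrt h$. Put
$$U=\sqrt\sigma\,\hat\eta+iq\hat\psi,\qquad \ell(\xi)=\sqrt\sigma\,q\,k^2-c\xi_1.$$
Multiply (2.5) by $q$ and (2.7) by $i\sqrt\sigma$, and add. This gives
$$\ell U=-qF+i\sqrt\sigma\,G\qquad\text{a.e. on }0<k<1.\tag{4.1}$$
By (2.3), $kU\in L^2(k<1)$.

By the implicit function theorem, the zero set of $\ell$ near the origin is a smooth curve $\xi_1=\gamma(\xi_2)$, with
$$\gamma(0)=\gamma'(0)=0,\qquad \gamma''(0)=2\sqrt{\sigma h}/c>0.$$
Fix a small closed disc $B\subset\{k<1\}$, centred at $0$, on which $|\ell|\le1$, $\gamma''(\xi_2)>0$, and $|\ell(\xi)|$ is comparable to $|\xi_1-\gamma(\xi_2)|$. For $0<\varepsilon,\rho\le1$, let
$$N_\varepsilon=\{\xi\in B:|\ell(\xi)|\le\varepsilon\},\qquad N_{\varepsilon,\rho}=N_\varepsilon\cap\{k\le\rho\}.$$
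Then $|N_{\varepsilon,\rho}|\le C\varepsilon\rho$.

### 4.2. Restriction estimates

We use the Stein–Tomas theorem [15, Chapter IX]: *if $\Gamma\subset\mathbb R^2$ is a compact smooth arc with nonvanishing curvature, then $\|\hat f\|_{L^2(\Gamma)}\le C\|f\|_{L^{6/5}(\mathbb R^2)}$.*

The constant is unchanged when $\Gamma$ is translated. The set $N_\varepsilon$ is covered by the translates $\Gamma+te_1$, $|t|\le C\varepsilon$, of a fixed arc of our curve. Integrating in $t$ gives
$$\|\hat f\|_{L^2(N_\varepsilon)}\le C\varepsilon^{1/2}\|f\|_{6/5}.$$
Interpolation with Plancherel's theorem, followed by duality, yields
$$\|\hat f\|_{L^2(N_\varepsilon)}\le C\varepsilon^{\frac32(\frac1s-\frac12)}\|f\|_s\qquad(6/5\le s\le2),\tag{4.2}$$
$$\|\mathcal F^{-1}(1_{N_\varepsilon}V)\|_p\le C\varepsilon^{\frac32(\frac12-\frac1p)}\|V\|_2\qquad(2\le p\le6).\tag{4.3}$$

Suppose that $\eta\in L^p$ for some $3\le p<\infty$. In (2.6) we then have $\eta f\in L^s$ with $1/s=1/2+1/p$, while $\hat M$ is bounded. So (2.8) and (4.2) give
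$$\|G\|_{L^2(N_{\varepsilon,\rho})}\le C\rho\big((\varepsilon\rho)^{1/2}+\varepsilon^{3/(2p)}\big)\le C\rho\,\varepsilon^{3/(2p)}.\tag{4.4}$$

### 4.3. Proof of Theorem 1 for $g=0$

**Step 1: $\eta\in L^p$ for every $p>6$.**

By (2.2), $c|\xi_1\hat\eta|\le k|\hat m|$. Together with (2.3), this shows that $W\hat\eta\in L^2(B)$, where
$$W=k+\frac{|\xi_1|}{k}\ge(k|\xi_1|)^{1/3}\ge|\xi_1\xi_2|^{1/3}.$$
Thus $W^{-1}\in L^t(B)$ for $t<3$. Hölder's inequality gives $1_B\hat\eta\in L^r$ for $1\le r<6/5$. By the Hausdorff–Young inequality and the Riemann–Lebesgue lemma,
$$\eta_B:=\mathcal F^{-1}(1_B\hat\eta)$$
belongs to $L^p$ for $6<p\le\infty$ and tends to zero at infinity.

Away from the origin, the Fourier transform of $\eta-\eta_B$ agrees with an $L^2$ function. So $\eta-\eta_B$ is an $L^2$ function plus a polynomial. The polynomial vanishes because $\eta-\eta_B\to0$ at infinity. Therefore
$$\eta-\eta_B\in L^2\cap L^\infty,\tag{4.5}$$
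which completes Step 1.

**Step 2: $\eta\in L^{13/3}$.**

Let $S_\varepsilon=N_\varepsilon\setminus N_{\varepsilon/2}$ and $\rho=\varepsilon^{2/5}$. Where $k>\rho$, use $kU\in L^2(B)$. Where $k\le\rho$, use (4.1), the boundedness of $qF$ on $B$, and (4.4) with $p=15/2$. We obtain
$$\|U\|_{L^2(S_\varepsilon)}\le\frac C\rho+\frac C\varepsilon\Big((\varepsilon\rho)^{1/2}+\rho\,\varepsilon^{1/5}\Big)\le C\varepsilon^{-2/5}.$$
The Cauchy–Schwarz inequality and (4.3) now give
$$\|U\|_{L^1(S_\varepsilon)}\le C\varepsilon^{1/10},\qquad \|\mathcal F^{-1}(1_{S_\varepsilon}U)\|_{13/3}\le C\varepsilon^{\frac{21}{52}-\frac25}=C\varepsilon^{1/260}.$$
The sets $S_{2^{-j}}$, $j\ge0$, partition $B$ up to a null set. Summing over them, we find that $1_BU\in L^1$ and $\mathcal F^{-1}(1_BU)\in L^{13/3}$.

Since $\eta$ and $\psi$ are real,
$$U(\xi)+\overline{U(-\xi)}=2\sqrt\sigma\,\hat\eta(\xi).$$
Hence $\sqrt\sigma\,\eta_B=\operatorname{Re}\mathcal F^{-1}(1_BU)\in L^{13/3}$. Step 2 follows from (4.5).

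**Step 3: $F(0)=0$.**

For small $\rho$, let
$$E_\rho=N_{\rho^3}\cap\{\rho/2\le k\le\rho\}.$$
Since $\gamma(\xi_2)=O(\xi_2^2)$, we have $|E_\rho|\ge C^{-1}\rho^4$. Apply (4.1), and then (4.4) with $p=13/3$ and $\varepsilon=\rho^3$:
$$\|qF\|_{L^2(E_\rho)}\le2\rho^2\|kU\|_{L^2(E_\rho)}+C\rho^{2+1/26}=o(\rho^2).$$
The last equality holds because $kU\in L^2(B)$ and $|E_\rho|\to0$.

Divide by $|E_\rho|^{1/2}$ and let $\rho\to0$. By continuity, $q(0)F(0)=0$. So $Q=0$, and the wave is trivial by Lemma 7. ∎

## 5. Infinite depth: proof of Theorem 3

Write $L=\|\nabla\eta\|_\infty=\tan\alpha$ and $\psi(x)=\phi(x,\eta(x))$. Subscripts $1,2$ on $\eta$ and $\psi$ denote derivatives. Keep the notation $K$ and $\mathcal R$, and put
$$I=\int_\Omega\phi_z^2,\qquad T=\sigma\int_\Sigma(1-n_3)\,dS,\qquad T'=\sigma\int_\Sigma(1-n_3^2)\,dS.$$
The function $\eta$ is bounded, since it is Lipschitz and square integrable.

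Let $\zeta=\theta(x/R)\theta_0(z/R)$, where $\theta,\theta_0\ge0$ are smooth, compactly supported and equal to $1$ near $0$. For large $R$, $\zeta=\theta(x/R)$ near $\Sigma$. All limits below are as $R\to\infty$.

**Step 1: Rellich estimates.** We have
$$\int_\Sigma\zeta\,\mathcal R\cdot n\,dS=\int_\Omega\mathcal R\cdot\nabla\zeta\to0.$$
On $\Sigma$,
$$\mathcal R\cdot n\,dS=\big(\tfrac12|\nabla\phi|^2+c\phi_z\eta_1\big)dx\ge\big(\tfrac14|\nabla\phi|^2-c^2\eta_1^2\big)dx.$$
Hence $\nabla\phi\in L^2(\Sigma)$ and $\nabla\psi\in L^2(\mathbb R^2)$.

Next, $\int_\Omega\mathcal R\cdot\nabla[\zeta(z-\eta)]=0$. The field $(z-\eta)\nabla\zeta$ is uniformly bounded and tends to zero pointwise. In the limit,
$$I-(2K-I)=2\int_\Omega\phi_z\,\nabla\eta\cdot\nabla'\phi\le2L\sqrt{I(2K-I)}.$$
Thus $I\le(L+\sqrt{1+L^2})^2(2K-I)$. This constant is the constant $\varphi(L^2)$ of [5]. Equivalently,
$$I\le(1+\sin\alpha)K.\tag{5.1}$$

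**Step 2: the impulse.** Flatten the Lipschitz boundary and apply Sobolev's inequality. After subtracting a constant, $\phi\in L^6(\Omega)$. Then $\psi\in L^4$, because $\psi^4\le4\int|\phi|^3|\phi_z|\,dz$ almost everywhere.

Green's formula gives
$$\int_\Omega\nabla\phi\cdot\nabla(\zeta\phi)=-c\int\zeta\psi\eta_1\,dx=c\int\eta\,(\zeta\psi_1+\psi\,\partial_1\zeta)\,dx.$$
The norms $\|\nabla\zeta\|_{L^3(\mathbb R^3)}$ are bounded, the support of $\nabla\zeta$ escapes to infinity, and $\|\nabla[\theta(\cdot/R)]\|_{L^4(\mathbb R^2)}\to0$. So the terms containing $\nabla\zeta$ vanish in the limit, and
$$c\int\eta\psi_1\,dx=2K.\tag{5.2}$$

**Step 3: two dilation identities.** For $Y\in C_c^\infty(\mathbb R^3;\mathbb R^3)$, Rellich's identity reads
$$\int_\Omega\Big(\sum_{i,j}\partial_i\phi\,\partial_j\phi\,\partial_iY_j-\tfrac12|\nabla\phi|^2\operatorname{div}Y\Big)=\int_\Sigma\Big((Y\cdot\nabla\phi)\partial_n\phi-\tfrac12|\nabla\phi|^2\,Y\cdot n\Big)dS.$$
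Use (1.1) and $n\,dS=(-\nabla\eta,1)\,dx$. With $Y$ evaluated on $\Sigma$, the right side becomes
$$c\int\big[Y_2(\psi_1\eta_2-\psi_2\eta_1)-Y_3\psi_1\big]dx+\sigma\int_\Sigma\operatorname{div}_\Sigma Y\,dS.$$

First take $Y=\zeta ze_3$. Then $\operatorname{div}_\Sigma Y=\zeta(1-n_3^2)-\eta n_3\,n'\cdot\nabla'\zeta$. Dominated convergence and (5.2) give
$$I-K=-2K+T'.\tag{5.3}$$

Next take $Y=(\zeta x,\zeta z)$. The left side tends to $-K$, and the $Y_3$ term tends to $-2K$. After an integration by parts, the $Y_2$ term is
$$-c\int\eta\big[\psi_1\partial_2(\zeta x_2)-\psi_2\partial_1(\zeta x_2)\big]dx,$$
which also tends to $-2K$.

For the area term, note that
$$\int_\Sigma(2\zeta+x\cdot\nabla'\zeta)n_3\,dS=\int\operatorname{div}(\zeta x)\,dx=0.$$
Therefore
$$\int_\Sigma\operatorname{div}_\Sigma Y\,dS=\int_\Sigma\Big[(2\zeta+x\cdot\nabla'\zeta)(1-n_3)-(x\cdot n'+\eta n_3)\,n'\cdot\nabla'\zeta\Big]dS\to\frac{2T}\sigma.$$
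Hence $-K=-4K+2T$, that is,
$$T=\tfrac32K.\tag{5.4}$$
For an identity of this type under decay assumptions, see Hur [11].

**Step 4: conclusion.** Suppose that $\eta\not\equiv0$. Since $\nabla\eta$ is continuous and square integrable, $0<|\nabla\eta|<L$ on some nonempty open set. Since $n_3\ge\cos\alpha$ everywhere, it follows that $T'>(1+\cos\alpha)T$. By (5.1), (5.3) and (5.4), we have $K>0$ and
$$(1+\sin\alpha)K\ge I=T'-K>\big(\tfrac12+\tfrac32\cos\alpha\big)K.$$
This says that $\sqrt{1+L^2}+2L>3$, or $L>2-2/\sqrt3$, contrary to the hypothesis. So $\eta=0$, and (5.2) gives $K=0$. ∎
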